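\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{corollary}[theorem]{\sc Corollary}
\newtheorem{lemma}[theorem]{\sc Lemma}
\numberwithin{equation}{section}

\def\wh{\widehat}
\def\wt{\widetilde}
\def\eps{\varepsilon}
\def\X{\mathcal X}
\def\F{\mathcal F}
\def\V{\mathcal V}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\EE{\mathbb E}
\def\PP{\mathbb P}
\def\bx{\mathbf x}
\def\fl{{\sf f}_{\lambda}}
\def\argmin{\mathop{\rm arg\,min}}
\def\avg{\mathop{\rm avg}\nolimits}

\begin{document}

\title[Universal aggregation with arbitrary random design]
{Universal aggregation for regression with arbitrary random design}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 62G08, Secondary 62C20, 62G35, 62J05}
\keywords{aggregation, distribution-free regression, heavy tails,
minimax risk, oracle inequalities, sparsity}

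\begin{abstract}
We aggregate $M$ arbitrary functions in regression with a random design of
arbitrary unknown law. The only assumptions are that the regression function
and the conditional variance of the noise are bounded.

We construct one aggregate that satisfies a sparsity oracle inequality with
leading constant one, optimal remainder and exponential deviations. It
therefore solves the model selection (MS), convex (C) and linear (L)
aggregation problems at the same time. For (L) aggregation at confidence
$1-\delta$ the remainder is of order $(M+\log(1/\delta))/n$. This removes
the factor $\log(n/M)$ from the best bound known so far.

The aggregate can be tuned from either the scale of the response or the
confidence level. For the bound in expectation neither is needed. We prove
that the optimal deviation bound is out of reach when both are unknown,
even for standard Gaussian noise.
\end{abstract}

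\maketitle

\section{Introduction}

\noindent Let $(X_1,Y_1),\dots,(X_n,Y_n)$ be independent copies of a pair
$(X,Y)$ with
\begin{equation}\label{model}
Y=f(X)+W,\qquad \EE(W\mid X)=0,
\end{equation}
where $X$ takes values in a measurable space $\X$ and has an unknown law
$\mu$. We write $\|\cdot\|$ for the norm of $L_2(\mu)$. Given functions
$f_1,\dots,f_M$, for instance estimators computed from another sample, put
$\fl=\sum_j\lambda_jf_j$ for $\lambda\in\RR^M$. The aim of aggregation is an
estimator $\wt f$ such that, with probability at least $1-e^{-t}$,
\begin{equation}\label{target}
\|\wt f-f\|^2\le\inf_{\lambda\in\Lambda}\|\fl-f\|^2
+C\Big(\psi_{n,M}+\frac tn\Big).
\end{equation}
The three problems of Nemirovski (2000) correspond to taking for $\Lambda$
the $M$ coordinate vectors (MS), the simplex (C), or $\RR^M$ (L). Tsybakov
(2003) identified the optimal rates
\begin{equation}\label{rates}
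\psi_{n,M}=\begin{cases}
(\log M)/n&\text{for (MS)},\\
M/n&\text{for (L), and for (C) if }M\le\sqrt n,\\
\sqrt{\log(eM/\sqrt n)/n}&\text{for (C) if }M>\sqrt n.
\end{cases}
\end{equation}

Bunea, Tsybakov and Wegkamp (2004), hereafter BTW, asked for a
\emph{universal} aggregate, one that solves the three problems
simultaneously. They showed that this follows from a single oracle
inequality in which a vector $\lambda$ with $s$ non-zero coordinates is
charged $s\log(eM/s)/n$. Their Theorem 3.1 is such an inequality for fixed
design and Gaussian noise, with a factor $1+\eps$ in front of the infimum.
Its random design counterpart, their Theorem 3.6, loses more. It requires
bounded $f_j$, confines $\lambda$ to an $\ell_1$ ball, which excludes (L)
aggregation, and has $M\vee n$ instead of $M$ under the logarithm.

For fixed design and Gaussian noise the question has since been settled.
Rigollet and Tsybakov (2011) obtained leading constant one in expectation,
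together with the correct dependence on the rank of the design. Dai,
Rigollet, Xia and Zhang (2014) obtained it with high probability. The
present paper treats random design, where the known results are less
complete.

For bounded data, (\ref{target}) is known for (MS) aggregation [Audibert
(2008), Lecu\'e and Rigollet (2014), Wintenberger (2017)] and for (C)
aggregation [Lecu\'e (2013)]. Sparsity oracle inequalities with leading
constant one are due to Alquier and Lounici (2011), Dalalyan and Tsybakov
(2012) and Gerchinovitz (2013). Their logarithmic factors involve $n$ and
the size of the coefficients. Wang, Paterlini, Gao and Yang (2014) give
adaptive rates in expectation when a bound on $f$ is known.

The main obstacle is (L) aggregation. The rate $M/n$ is attained in
expectation for every $\mu$ [Forster and Warmuth (2002)], and in deviation
under conditions on $\mu$ [Audibert and Catoni (2011)]. Mourtada,
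Va\v{s}kevi\v{c}ius and Zhivotovskiy (2021), hereafter MVZ, showed that
without such conditions both the Forster--Warmuth estimator and truncated
least squares can have constant excess risk with constant probability.
Assuming only $\EE(Y^2\mid X)\le m^2$, they constructed an estimator,
depending on both $m$ and $t$, with remainder
\begin{equation}\label{mvz}
Cm^2\,\frac{M\log(n/M)+t}{n}.
\end{equation}
To our knowledge (\ref{mvz}) has not been improved. Tajdini, Lee, Scarlett
and Jamieson (2026) use it as the best known guarantee.

In Section 3 we prove the inequality of BTW for random design with leading
constant one, with the infimum over all of $\RR^M$, with no extra logarithm,
and with exponential deviations. Nothing is assumed about $\mu$ or the
$f_j$, and the noise needs only a bounded conditional variance. In
particular, (\ref{mvz}) improves to $Cm^2(M+t)/n$. The aggregate uses an
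upper bound on $m$ and does not depend on $t$.

The difficulty is that the oracle $\fl$ may be very large on a set of small
measure, and a few design points in that set can ruin least squares. We show
that it suffices to discard $O(t)$ design points. They cannot be identified
from the data, but a random quarter of the sample misses all of them with
probability $e^{-O(t)}$. We therefore aggregate over subsamples, at a price
of order $t/n$.

In Section 4 we select the scale from the data. This gives the same
inequality when $t$ is given and $m$ is unknown, and its version in
expectation with no tuning at all.

Section 5 shows that the remainder is optimal, and that no estimator attains
it for all $m$ and all $t$ at once.

\section{Notation and assumptions}

\noindent We assume throughout that $n\ge2$, $M\ge1$, and that the following
conditions hold.\medskip

\noindent{\sc Assumption (A1)} {\it $\EE(W^2\mid X)\le\sigma^2$ almost
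surely.}\medskip

\noindent{\sc Assumption (A2)} {\it $|f(x)|\le L$ for all $x\in\X$.}\medskip

We put $m^2=\sigma^2+L^2$, assume $m>0$, and call $m$ the \emph{scale}. Up
to a factor 2, (A1) and (A2) amount to the condition
$\EE(Y^2\mid X)\le m^2$ of MVZ. The $f_j$ are arbitrary real measurable
functions.

For $J\subset\{1,\dots,M\}$ let $V_J$ be the span of $\{f_j:j\in J\}$, and
let $d_J$ be its dimension when functions equal $\mu$-a.e.\ are identified.
The number $R=d_{\{1,\dots,M\}}\le M$ is the rank of the dictionary. It need
not be known. Let $M(\lambda)$ be the number of non-zero coordinates of
$\lambda$, and set
\[
\kappa(\lambda)=\min\Big\{R,\ M(\lambda)\log\frac{eM}{M(\lambda)}\Big\},
\qquad\kappa(0)=0 .
\]
We write $|\cdot|$ and $u\cdot v$ for the Euclidean norm and scalar product,
$\langle\cdot,\cdot\rangle$ for the scalar product of $L_2(\mu)$, and
$T_Bu=\max\{-B,\min\{u,B\}\}$. The letters $C,c$ denote positive absolute
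constants whose values may change.

Three standard facts will be used repeatedly. First, $e^u\le1+u+u^2$ for
$u\le1$, and $e^{T_1u}\le1+u+u^2$ for all $u$. Hence, for $B\ge m$ and any
real $v$, possibly depending on $X$,
\begin{equation}\label{catoni}
\EE\big[\exp\{\pm T_1(vY/B)\}\mid X\big]\le\exp\{\pm vf(X)/B+v^2\}.
\end{equation}
This use of truncation goes back to Catoni (2012). Second, the Kullback
divergence $K$ satisfies, for bounded $G$,
\begin{equation}\label{dv}
\int G\,dQ\le K(Q,P)+\log\int e^G\,dP .
\end{equation}
Third, by Ville's inequality, a non-negative supermartingale started at 1
ever reaches $e^u$ with probability at most $e^{-u}$.

Let $n_0=\lfloor n/2\rfloor\ge n/3$. As in MVZ, one part of the data
produces bounded candidates and another part aggregates them. The first
$n_0$ observations are used to build a prior on the candidates. The next
$n_0$ are denoted by $(X_i',Y_i')$, $1\le i\le n_0$. Let $\F_i$ be generated
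by the first part and by $(X_s',Y_s')$, $s\le i$.

\subsection{\sc The prior}
Fix $B>0$ and put $k=\lfloor n_0/4\rfloor$. For a set $J$, a tuple
$\bx\in\X^k$ and a point $x\in\X$, consider the matrix of the orthogonal
projection of $\RR^{k+1}$ onto
\[
\{(g(x_1),\dots,g(x_k),g(x)):\ g\in V_J\}.
\]
Write its last column as $(a_J(\bx;x),h_J(\bx;x))\in\RR^k\times\RR$. Since
the matrix is symmetric and idempotent,
\begin{equation}\label{lev}
|a_J(\bx;x)|^2\le h_J(\bx;x)\le1 .
\end{equation}
The coordinates of $a_J$ are the weights of the unregularized forecaster of
Vovk (2001) and Azoury and Warmuth (2001).

For $I\subset\{1,\dots,n_0\}$ with $k$ elements, let $X_I=(X_i)_{i\in I}$
and
\[
\V_{J,I}=\{(g(X_i))_{i\in I}:\ g\in V_J\}.
\]
Note that $a_J(X_I;x)\in\V_{J,I}$ for every $x$. Define
\begin{equation}\label{thetahat}
\wh\theta_{J,I}=\argmin_{\theta\in\V_{J,I}}\int_{\V_{J,I}}
\exp\Big\{\sum_{i\in I}T_1\Big(\frac{v_iY_i}B\Big)
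-\frac{v\cdot\theta}B-2|v|^2\Big\}\,dv ,
\end{equation}
with $\wh\theta_{J,I}=0$ if $\V_{J,I}=\{0\}$. The criterion is strictly
convex and tends to infinity with $|\theta|$, so the minimizer exists and is
unique.

We weight the sets $J$ much as Rigollet and Tsybakov (2011) do. A proper
subset $J$ of cardinality $s$ receives $\pi_J=e^{-2}(s/(eM))^{2s}$, where
$0^0=1$. As $\binom Ms\le(eM/s)^s$, these weights add up to less than $1/2$.
The remaining mass goes to $J=\{1,\dots,M\}$. Choosing either the support of
$\lambda$ or the full set, we find for every $\lambda$ a set $J$ with
\begin{equation}\label{choiceJ}
\fl\in V_J,\qquad d_J+\log(1/\pi_J)\le3\kappa(\lambda)+2 .
\end{equation}

The prior $\Pi_B$ is the law of the following label $\omega=(J,I,\theta)$.
Draw $J$ from $\pi$. Independently, draw $I$ uniformly among the $k$-subsets
of $\{1,\dots,n_0\}$. Then draw $\theta$ from the Gaussian law on $\V_{J,I}$
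with mean $\wh\theta_{J,I}$ and covariance $B^2$ times the identity. The
candidate attached to $\omega$ is
\[
\varphi_{B,\omega}(x)=T_B\big(a_J(X_I;x)\cdot\theta\big).
\]

\subsection{\sc The aggregate}
For functions $v,p$ on $\X$, define the score
\[
\xi_B(v,p;x,y)=T_1\Big(\frac{v(x)y}B\Big)-\frac{v(x)p(x)}B-5v^2(x).
\]
Given functions $p_1,\dots,p_i$, put $S_0=0$ and
\begin{equation}\label{SZ}
S_i(\omega)=\sum_{s=1}^i\xi_B\Big(\frac{\varphi_{B,\omega}-p_s}{40B},
\,p_s;\,X_s',Y_s'\Big),\qquad Z_i=\int e^{S_i}\,d\Pi_B .
\end{equation}
The aggregate $\wt f_B$ is defined recursively by
\begin{equation}\label{agg}
p_{i+1}=\frac1{Z_i}\int\varphi_{B,\omega}\,e^{S_i(\omega)}\,\Pi_B(d\omega),
\qquad \wt f_B=\frac1{n_0}\sum_{i=1}^{n_0}p_i .
\end{equation}
This is a truncated form of exponential weighting with a second order
correction. Such corrections were used to obtain deviation bounds by
Wintenberger (2017) and by van der Hoeven, Zhivotovskiy and Cesa-Bianchi
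(2023).

\section{Optimal aggregation with a known scale}

\subsection{\sc Oracle inequalities}
The following theorem is our main result.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for all $B\ge m$ and $t\ge1$,
with probability at least $1-e^{-t}$,
\begin{equation}\label{oracle}
\|\wt f_B-f\|^2\le\inf_{\lambda\in\RR^M}
\Big\{\|\fl-f\|^2+CB^2\,\frac{\kappa(\lambda)+t}n\Big\}.
\end{equation}
\end{theorem}

The proof is given in Section 3.2. We first deduce the three bounds
(\ref{target}). They all hold on the event (\ref{oracle}).

\begin{corollary}[MS]\label{corMS}
For $B\ge m$ and $t\ge1$, with probability at least $1-e^{-t}$,
\[
\|\wt f_B-f\|^2\le\min_{1\le j\le M}\|f_j-f\|^2+CB^2\,\frac{\log M+t}n .
\]
\end{corollary}
\begin{proof}
A coordinate vector has $\kappa(\lambda)\le1+\log M$.
\end{proof}

\begin{corollary}[L]\label{corL}
For $B\ge m$ and $t\ge1$, with probability at least $1-e^{-t}$,
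\[
\|\wt f_B-f\|^2\le\inf_{\lambda\in\RR^M}\|\fl-f\|^2+CB^2\,\frac{R+t}n .
\]
\end{corollary}
\begin{proof}
We have $\kappa(\lambda)\le R$ for all $\lambda$.
\end{proof}

\begin{corollary}[C]\label{corC}
Let $B\ge m$, $B\ge\max_j\|f_j\|$ and $t\ge1$, and let $\psi_{n,M}$ be the
(C) rate in (\ref{rates}). With probability at least $1-e^{-t}$,
\[
\|\wt f_B-f\|^2\le\inf_{\sum_j|\lambda_j|\le1}\|\fl-f\|^2
+CB^2\Big(\psi_{n,M}+\frac tn\Big).
\]
\end{corollary}
\begin{proof}
We argue as BTW do. If $M\le\sqrt n$, apply Corollary \ref{corL}. Otherwise
put $u=\log(eM/\sqrt n)>1$. If $u\ge n$, take $\lambda=0$ in (\ref{oracle})
and use $\|f\|^2\le B^2\le B^2\psi_{n,M}$. If $u<n$, let $x=\sqrt{n/u}$ and
$s=\lceil x\rceil$. Then $s\le\min\{2x,M\}$ and
$\log(eM/s)\le u+\frac12\log u\le2u$. Since $y\log(eM/y)$ increases on
$(0,M]$, every $\lambda'$ with $M(\lambda')\le s$ has
$\kappa(\lambda')/n\le4xu/n=4\psi_{n,M}$. By Lemma \ref{maurey}, passing to
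such vectors costs at most $B^2/s\le B^2\psi_{n,M}$.
\end{proof}

\subsection{\sc Proof of Theorem \ref{main}}
Throughout this subsection $B\ge m$. The first four lemmas show that $\Pi_B$
is close to a measure whose candidates are, on average, almost as good as
the oracle. The last two show that the aggregate competes with that measure.

Fix $J$ and $g\in V_J$, and drop $J$ from $a_J$, $h_J$ and $d_J$. Consider
the noiseless predictor
\[
p(\bx;x)=T_B\Big(\sum_{i=1}^ka_i(\bx;x)f(x_i)\Big),
\]
and the following function of $(\bx;x)$, where $f$ and $g$ are evaluated
at $x$:
\begin{equation}\label{U}
U=(p-f)^2-(g-f)^2+\tfrac13(g-p)^2+2B^2h .
\end{equation}
It is symmetric in $x_1,\dots,x_k$. For $\bx\in\X^{k+1}$, let $\bx^{-i}$ be
$\bx$ with its $i$th entry deleted. We start with a leave-one-out bound in
the style of Forster and Warmuth (2002) and MVZ. The term
$\frac13(g-p)^2$ retained here will absorb the fluctuations caused by large
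values of $g$.

\begin{lemma}\label{loo}
For $\mu^{k+1}$-almost all $\bx$,\quad
$\sum_{i=1}^{k+1}U(\bx^{-i};x_i)\le7B^2d$.
\end{lemma}
\begin{proof}
Let $P$ be the orthogonal projection onto the space of restrictions of $V_J$
to $x_1,\dots,x_{k+1}$. Then $h_i:=h(\bx^{-i};x_i)=P_{ii}$. The elements of
$V_J$ that vanish $\mu$-a.e.\ form a finite-dimensional space, so they all
vanish on one set of full measure. Hence $\sum_ih_i={\rm rank}\,P\le d$
almost everywhere.

Identify $f$ and $g$ with their vectors of values. Put $u=Pf$, $q_i=T_Bu_i$
and $p_i=p(\bx^{-i};x_i)$. Then $p_i=T_B(u_i-h_if(x_i))$, so that
$|p_i-q_i|\le Bh_i$. The entries of $p$, $q$ and $f$ lie in $[-B,B]$, and
therefore
\[
|p-f|^2\le|q-f|^2+4B^2d,\qquad|p-q|^2\le B^2d .
\]
Since $(u_i-q_i)(q_i-f(x_i))\ge0$ and $Pg=g$,
\[
|q-f|^2+|u-q|^2\le|u-f|^2=|g-f|^2-|g-u|^2 .
\]
Finally, $\frac13|g-p|^2\le|g-u|^2+|u-q|^2+|q-p|^2$. Adding these bounds
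gives $|p-f|^2-|g-f|^2+\frac13|g-p|^2\le5B^2d$. The last term of (\ref{U})
contributes at most $2B^2d$.
\end{proof}

The next lemma turns a leave-one-out bound into a deviation bound for an
average over subsamples. Conversions of this kind were obtained by Aden-Ali,
Cherapanamjeri, Shetty and Zhivotovskiy (2023) for realizable problems, and
by Mathiasen, Qian and Zhivotovskiy (2026) for agnostic classification. Our
proof conditions on the exceptional event, a device found in Csisz\'ar
(1984).

\begin{lemma}\label{sub}
Let $N>k$ and let $X_1,\dots,X_N$ be independent with law $\nu$. Let
$G(\bx;x)\ge-1$ be bounded and symmetric in $\bx=(x_1,\dots,x_k)$, and
suppose that $\sum_{i=1}^{k+1}G(\bx^{-i};x_i)\le\beta$ holds
$\nu^{k+1}$-a.e. For $t>0$, with probability at least $1-e^{-t}$,
\begin{equation}\label{subeq}
\binom Nk^{-1}\sum_{I}\int(G-G^2)(X_I;x)\,\nu(dx)
\le\frac\beta{k+1}+\frac t{N-k},
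\end{equation}
where the sum runs over the $k$-subsets of $\{1,\dots,N\}$.
\end{lemma}
\begin{proof}
Suppose that the event $E$ on which (\ref{subeq}) fails has probability
greater than $e^{-t}$. Let $Q$ be the law of $(X_1,\dots,X_N)$ given $E$,
and $Q_j$ the law of the first $j$ coordinates under $Q$. The measure $Q$ is
exchangeable and $K(Q,\nu^N)=-\log\PP(E)<t$. By the chain rule,
\[
K(Q,\nu^N)=\sum_{j=0}^{N-1}\delta_j,\qquad
\delta_j=K(Q_{j+1},Q_j\otimes\nu)\ge0 .
\]
For $j\ge1$, deleting the first coordinate maps $Q_{j+1}$ to $Q_j$ and
$Q_j\otimes\nu$ to $Q_{j-1}\otimes\nu$. The divergence cannot increase under
a map, so $\delta_{j-1}\le\delta_j$. It follows that $\delta_k\le t/(N-k)$.

Now apply (\ref{dv}) to $-G$, and use $e^{-G}\le1-G+G^2$ and $\log y\le y-1$:
\[
\int(G-G^2)\,d(Q_k\otimes\nu)\le\int G\,dQ_{k+1}+\delta_k
\le\frac\beta{k+1}+\frac t{N-k}.
\]
The last step uses that $Q_{k+1}$ is exchangeable and absolutely continuous
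with respect to $\nu^{k+1}$. By exchangeability again, the first integral is
the $Q$-expectation of the left side of (\ref{subeq}). This contradicts
$Q(E)=1$.
\end{proof}

Let $\theta_{J,I}$ be the orthogonal projection of $(f(X_i))_{i\in I}$ onto
$\V_{J,I}$. Since $a(X_I;x)\in\V_{J,I}$,
\begin{equation}\label{ptheta}
p(X_I;x)=T_B\big(a(X_I;x)\cdot\theta_{J,I}\big).
\end{equation}
The estimator (\ref{thetahat}), which is in the spirit of Catoni and Giulini
(2017), estimates $\theta_{J,I}$ with a subgaussian error.

\begin{lemma}\label{mean}
Almost surely,
\[
\EE\Big[\exp\Big\{\frac{|\wh\theta_{J,I}-\theta_{J,I}|^2}{32B^2}\Big\}
\ \Big|\ X_1,\dots,X_{n_0}\Big]\le2^{d/2}.
\]
\end{lemma}
\begin{proof}
Condition on the design, rescale so that $B=1$, and drop the indices. The
dimension $d'$ of $\V$ is almost surely at most $d$, and we may assume
$d'\ge1$. Put $s(v)=\sum_{i\in I}T_1(v_iY_i)$ and let $\Phi$ be the criterion
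in (\ref{thetahat}). By (\ref{catoni}),
$\EE e^{s(v)}\le e^{v\cdot\theta+|v|^2}$ for $v\in\V$. Thus
\[
\EE\,\Phi(\theta)\le\int_\V e^{-|v|^2}dv=2^{d'/2}\int_\V e^{-2|v|^2}dv .
\]
As $s$ is odd, $\Phi(\theta)=\int_\V e^{-s(v)+v\cdot\theta-2|v|^2}dv$. The
minimality of $\wh\theta$ and the Cauchy--Schwarz inequality give
\[
\Phi(\theta)\ge\sqrt{\Phi(\theta)\Phi(\wh\theta)}
\ge\int_\V e^{v\cdot(\theta-\wh\theta)/2-2|v|^2}dv
=e^{|\theta-\wh\theta|^2/32}\int_\V e^{-2|v|^2}dv .
\]
Taking expectations proves the lemma.
\end{proof}

\begin{lemma}\label{prior}
Let $t\ge1$ and let $\lambda$ satisfy $\|\fl\|<\infty$. There is an
$\F_0$-measurable probability measure $\rho$ on the labels such that, with
probability at least $1-3e^{-t}$,
\begin{align}
\int\|\varphi_{B,\omega}-f\|^2\rho(d\omega)
&\le\|\fl-f\|^2+CB^2\,\frac{\kappa(\lambda)+t}n,\label{risk}\\
K(\rho,\Pi_B)&\le C(\kappa(\lambda)+t).\label{kl}
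\end{align}
\end{lemma}
\begin{proof}
Let $c_0=6\cdot3456$ and $\eps=c_0t/n_0$. If $\eps>1/6$, then $\rho=\Pi_B$
works, because $\|\varphi_{B,\omega}-f\|^2\le4B^2\le24B^2\eps$. Assume from
now on that $\eps\le1/6$. Take $g=\fl$ and $J$ as in (\ref{choiceJ}).

\smallskip\noindent{\sl Step 1: definition of $\rho$.} Put
\[
b=\|g-T_Bg\|,\qquad B'=B+b/\sqrt\eps,\qquad A=\{x:|g(x)|\le B'\}.
\]
By Chebyshev's inequality $\mu(A^c)\le\eps$; if $b=0$, then $\mu(A^c)=0$.
Let $\mathcal I=\{i\le n_0:X_i\in A\}$ and let $N$ be its cardinality. Since
$\EE e^{n_0-N}\le e^{2n_0\eps}$, with probability at least $1-e^{-t}$,
\begin{equation}\label{few}
n_0-N\le2n_0\eps+t\le3c_0t\le n_0/2 .
\end{equation}
If (\ref{few}) fails, put $\rho=\Pi_B$. Otherwise $N\ge2k$ and
$N-k\ge n_0/4$. In that case, under $\rho$ the set $J$ is fixed, $I$ is
uniform among the $k$-subsets of $\mathcal I$, and $\theta$ is Gaussian on
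$\V_{J,I}$ with mean $\theta_{J,I}$ and covariance $B^2$ times the identity.
We write $\avg_I$ for the average over these subsets, and we work on
(\ref{few}).

\smallskip\noindent{\sl Step 2: the divergence.} We have
\[
K(\rho,\Pi_B)=\log\frac1{\pi_J}+\log\frac{\binom{n_0}k}{\binom Nk}
+\avg_I\frac{|\wh\theta_{J,I}-\theta_{J,I}|^2}{2B^2}.
\]
The ratio of binomial coefficients equals $\prod_{i=N+1}^{n_0}i/(i-k)$,
which is at most $2^{n_0-N}\le2^{3c_0t}$. The set $\mathcal I$ depends only
on the design. So Lemma \ref{mean} and the inequalities of Jensen and Markov
show that the last term is at most $8d+16t$ outside an event of probability
$e^{-t}$. With (\ref{choiceJ}), this gives (\ref{kl}).

\smallskip\noindent{\sl Step 3: the Gaussian perturbation.} For $|y|\le B$,
the function $u\mapsto(T_Bu-y)^2-u^2$ is concave: it is continuous, and its
derivative is $-2y$ on $(-B,B)$ and $-2u$ outside $[-B,B]$. Hence, for a
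centered square integrable variable $\zeta$,
\[
\EE(T_B(u+\zeta)-y)^2\le(T_Bu-y)^2+\EE\zeta^2 .
\]
Write $p_I=p(X_I;\cdot)$ and $h_I=h(X_I;\cdot)$. By (\ref{ptheta}) and
(\ref{lev}),
\begin{equation}\label{pert}
\int\|\varphi_{B,\omega}-f\|^2\rho(d\omega)
\le\avg_I\Big\{\|p_I-f\|^2+B^2\int h_I\,d\mu\Big\}.
\end{equation}

\smallskip\noindent{\sl Step 4: the risk of the noiseless predictors.} Put
\[
\Gamma=(p-f)^2-(g-f)^2+\tfrac16(g-p)^2+B^2h,\qquad\eta=\frac1{432B'^2}.
\]
For all $(\bx;x)$ we have $\Gamma\le\frac43(p-f)^2+B^2\le7B^2$, because
$(g-p)^2\le2(g-f)^2+2(p-f)^2$. For $x\in A$ we have $|g-p|\le2B'$, and so
\[
|U-2B^2h|=|g-p|\,\big|2(f-p)-\tfrac23(g-p)\big|\le6B'|g-p|\le12B'^2 .
\]
Thus, for $x\in A$, the function $\eta U$ is bounded and at least $-1$, and
\[
\eta U^2\le\eta\{72B'^2(g-p)^2+8B^4h\}\le\tfrac16(g-p)^2+B^2h .
\]
This means that $\Gamma\le U-\eta U^2$ for $x\in A$.

Given $\mathcal I$, the points $X_i$, $i\in\mathcal I$, are independent with
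law $\nu=\mu(\cdot\mid A)$. By Lemma \ref{loo}, we can apply Lemma \ref{sub}
on the space $A$ with $G=\eta U$ and $\beta=7\eta B^2d$. Outside an event of
probability $e^{-t}$ we obtain
\[
\avg_I\int\Gamma(X_I;x)\,\nu(dx)\le\frac{28B^2d+1728B'^2t}{n_0}
\le\frac{B^2(28d+3456t)}{n_0}+\frac{b^2}6 .
\]
Here we used $k+1\ge n_0/4$, $N-k\ge n_0/4$, $B'^2\le2B^2+2b^2/\eps$ and the
value of $c_0$. The right side is non-negative and $\Gamma\le7B^2$ on $A^c$.
Therefore
\[
\avg_I\int\Gamma(X_I;x)\,\mu(dx)
\le\frac{B^2(28d+3456t)}{n_0}+\frac{b^2}6+7B^2\eps .
\]
Since $|p_I|\le B$, we have $\|g-p_I\|\ge b$. The term $\frac16(g-p)^2$ in
$\Gamma$ thus cancels $b^2/6$, and the right side of (\ref{pert}) is at most
$\|g-f\|^2+CB^2(d+t)/n_0$. By (\ref{choiceJ}), this proves (\ref{risk}).
\end{proof}

We turn to the second part of the sample.

\begin{lemma}\label{step}
Let $p$ and $v$ be fixed functions with $|p|\le B$ and $|v|\le1/20$, and let
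$\xi=\xi_B(v,p;X,Y)$. Then
\begin{align}
\EE(e^{\xi}\mid X)&\le1+v(X)\{f(X)-p(X)\}/B,\label{up}\\
\EE e^{-\xi}&\le\exp\{-\langle v,f-p\rangle/B+20\|v\|^2\}.\label{down}
\end{align}
\end{lemma}
\begin{proof}
Put $z=v(f-p)/B$, so that $|z|\le2|v|\le1/10$. By (\ref{catoni}),
\[
\EE(e^\xi\mid X)\le e^{z-4v^2}\le e^{z-z^2}\le1+z .
\]
In the same way $\EE(e^{-\xi}\mid X)\le e^u$ with $u=-z+6v^2$. As
$|u|\le3|v|\le1$, we get $e^u\le1+u+u^2\le1-z+20v^2$. Integrating over $X$
and using $1+y\le e^y$ gives (\ref{down}).
\end{proof}

The last lemma is stated for a general sequence $p_i$, since it is needed
again in Section 4.

\begin{lemma}\label{compare}
For $1\le i\le n_0$ let $p_i$ be any bounded $\F_{i-1}$-measurable function.
Let $\bar p$ be their average and define $Z_{n_0}$ by (\ref{SZ}). For every
$\lambda\in\RR^M$ and $t\ge1$, the following holds with probability at least
$1-4e^{-t}$: if $|p_i|\le B$ for all $i$, then
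\[
\|\bar p-f\|^2\le\|\fl-f\|^2+CB^2\,\frac{\kappa(\lambda)+t}n
+\frac{80B^2}{n_0}\log Z_{n_0}.
\]
\end{lemma}
\begin{proof}
We may assume $\|\fl\|<\infty$. We may also assume that $|p_i|\le B$ always,
since replacing $p_i$ by $T_Bp_i$ changes nothing in the case of interest.
With $v=(\varphi_{B,\omega}-p_i)/(40B)$ we have $|v|\le1/20$ and
\[
D_i(\omega):=\frac{\|p_i-f\|^2-\|\varphi_{B,\omega}-f\|^2}{80B^2}
=\frac{\langle v,f-p_i\rangle}B-20\|v\|^2 .
\]
Applying (\ref{down}) conditionally on $\F_{i-1}$ for $i=n_0,\dots,1$, we
find for each $\omega$
\[
\EE\Big[\exp\Big\{\sum_iD_i(\omega)-S_{n_0}(\omega)\Big\}\ \Big|\ \F_0\Big]
\le1 .
\]
Let $\rho$ be given by Lemma \ref{prior}. By the inequalities of Jensen and
Markov, followed by (\ref{dv}), with probability at least $1-e^{-t}$,
\[
\int\sum_iD_i\,d\rho\le t+\int S_{n_0}\,d\rho
\le t+K(\rho,\Pi_B)+\log Z_{n_0}.
\]
It remains to use $\|\bar p-f\|^2\le n_0^{-1}\sum_i\|p_i-f\|^2$ together
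with (\ref{risk}) and (\ref{kl}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The functions (\ref{agg}) satisfy $|p_{i+1}|\le B$ and
\[
\int(\varphi_{B,\omega}-p_{i+1})\,e^{S_i(\omega)}\,\Pi_B(d\omega)=0
\quad\text{on }\X .
\]
By (\ref{up}), $(Z_i)$ is a supermartingale with $Z_0=1$. Hence
$\log Z_{n_0}\le t$ with probability at least $1-e^{-t}$. By Lemma
\ref{compare}, for each fixed $\lambda$, the loss $\|\wt f_B-f\|^2$ is
bounded by the expression in braces in (\ref{oracle}) with probability at
least $1-5e^{-t}$. Replacing $t$ by $t+\log5\le3t$ removes the factor 5. The
expression in braces is not random, so it suffices to apply this to one
$\lambda$ that minimizes it up to $B^2/n$, and to increase $C$.
\end{proof}

\section{Optimal aggregation with a data dependent scale}

\noindent We now suppose that nothing is known about $\sigma$ and $L$. The
procedure keeps the weights of Section 2.2 at all scales $B_j=8^j$,
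$j\in\ZZ$, and predicts at the largest scale whose total weight has reached
a threshold $e^H$. The number $H\ge1$ is its only parameter.

Labels are now pairs $(l,\omega)$ with $l\in\ZZ$. At level $j$ we use the
probability measure
\[
\overline\Pi_j=\sum_{l\ge j}2^{j-l-1}\,\delta_l\otimes\Pi_{B_l},
\qquad\text{which satisfies }\ \overline\Pi_j\le2\,\overline\Pi_{j-1}.
\]
Here $\delta_l$ is the unit mass at $l$. Given $p_1,\dots,p_i$, put
$v_s(l,\omega)=(\varphi_{B_l,\omega}-p_s)/(40B_l)$ and
\begin{gather*}
S_{j,i}(l,\omega)=\sum_{s=1}^i\xi_{B_j}(v_s(l,\omega),p_s;X_s',Y_s'),
\qquad Z_{j,i}=\int e^{S_{j,i}}\,d\overline\Pi_j,\\
\wh\jmath_i=\sup\Big\{j:\ \max_{s\le i}Z_{j,s}\ge e^H\Big\}.
\end{gather*}
If $\wh\jmath_i=-\infty$, as is the case for $i=0$, let $p_{i+1}=0$.
Otherwise, with $j=\wh\jmath_i$, let
\[
p_{i+1}=T_{B_j}q_{i+1},\qquad
q_{i+1}=\frac{\int B_l^{-1}\varphi_{B_l,\omega}\,e^{S_{j,i}}\,
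d\overline\Pi_j}{\int B_l^{-1}e^{S_{j,i}}\,d\overline\Pi_j}.
\]
Because $\xi_B(v,p;x,y)\le(|y|+|p(x)|)^2/(20B^2)$ for every $v$, each
$Z_{j,i}$ is finite and $\limsup_{j\to\infty}Z_{j,i}\le1$. So
$\wh\jmath_i<\infty$ and the recursion is well defined. The aggregate is
$\wh f_H=n_0^{-1}\sum_{i=1}^{n_0}p_i$.

\begin{theorem}\label{adapt}
There is an absolute constant $C$ such that, for all $H\ge1$ and $t\ge1$,
with probability at least $1-e^{-t}$,
\[
\|\wh f_H-f\|^2\le\inf_{\lambda\in\RR^M}\Big\{\|\fl-f\|^2
+Cm^2e^{9t/H}\,\frac{\kappa(\lambda)+H+t}n\Big\}.
\]
\end{theorem}

\begin{corollary}\label{coradapt}
For every $t\ge1$, the aggregate $\wh f_t$ satisfies (\ref{oracle}) with
$B=m$, with probability at least $1-e^{-t}$. Moreover,
\[
\EE\|\wh f_{10}-f\|^2\le\inf_{\lambda\in\RR^M}
\Big\{\|\fl-f\|^2+Cm^2\,\frac{\kappa(\lambda)+1}n\Big\}.
\]
\end{corollary}
\begin{proof}
The first claim is the case $H=t$. For the second, fix $\lambda$ and let
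$\Delta(t)$ be the remainder in Theorem \ref{adapt} with $H=10$. The
expectation of $\|\wh f_{10}-f\|^2-\|\fl-f\|^2$ is at most
$\Delta(1)+\sum_{t=1}^\infty\Delta(t+1)e^{-t}\le Cm^2(\kappa(\lambda)+1)/n$.
\end{proof}

The (MS), (L) and (C) bounds for these aggregates follow as in Section 3.1.

\begin{proof}[Proof of Theorem \ref{adapt}]
Let $j_*$ be the smallest $j$ with $B_j\ge m$. The levels $\wh\jmath_i$ are
non-decreasing in $i$. Define the stopping times
$\tau_j=\min\{i\le n_0:\wh\jmath_i\ge j\}$, with $\min\emptyset=\infty$, and
put
\[
Z_j^*=\max\{Z_{j,i}:\ i\le\tau_{j+1}\wedge n_0\}.
\]

\smallskip\noindent{\sl Step 1: the weight at a level $j\ge j_*$.}
For $i<\tau_j$ we have $Z_{j,i}<e^H$. If $\tau_j<\infty$, then
$|p_{\tau_j}|\le B_j$, so the scores $\xi_{B_j}$ at time $\tau_j$ are at most
$1+|v|-5v^2\le1.05$. Hence $Z_{j,\tau_j}\le e^{H+1.05}$.

On the event $\{\tau_j\le i<\tau_{j+1}\}\in\F_i$ we have $\wh\jmath_i=j$.
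There $|p_{i+1}|\le B_j$, and $|v_{i+1}(l,\omega)|\le1/20$ for $l\ge j$. The
function $\int v_{i+1}e^{S_{j,i}}\,d\overline\Pi_j$ is a positive multiple of
$q_{i+1}-p_{i+1}$, and $(q_{i+1}-p_{i+1})(f-p_{i+1})\le0$ because
$|f|\le B_j$. So (\ref{up}) gives $\EE(Z_{j,i+1}\mid\F_i)\le Z_{j,i}$ on
this event. Ville's inequality, applied between $\tau_j$ and $\tau_{j+1}$,
yields
\begin{equation}\label{ville}
\PP\big(Z_j^*>e^{H+1.05+u}\mid\F_{\tau_j\wedge n_0}\big)\le e^{-u},
\qquad u>0 .
\end{equation}
Let $E_j=\{Z_j^*>e^{4H}/2\}$, an event of $\F_{\tau_{j+1}\wedge n_0}$. Since
$3H-1.05-\log2\ge H$, successive conditioning in (\ref{ville}) gives
\begin{equation}\label{chain}
\PP(E_j\cap E_{j+1}\cap\dots\cap E_{j+r-1})\le e^{-rH},
\qquad j\ge j_*,\ r\ge1 .
\end{equation}

\smallskip\noindent{\sl Step 2: comparison of consecutive levels.}
Let $j=j_*+r$ with $r\ge1$. For any fixed functions $v,p$, and with
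$y=v(X)Y/B_j$, the scores at $(X,Y)$ satisfy
\[
\xi_{B_j}-\tfrac18\xi_{B_{j-1}}=T_1y-\tfrac18T_1(8y)-\tfrac{35}8v^2(X)
\le{\bf 1}\{|y|>\tfrac18\}-\tfrac{35}8v^2(X).
\]
By Chebyshev's inequality, $\PP(|y|>\frac18\mid X)\le64^{1-r}v^2(X)$.
Therefore
\[
\EE\big[\exp\{2r(\xi_{B_j}-\tfrac18\xi_{B_{j-1}})\}\mid X\big]
\le\exp\big\{v^2(X)\big(e^{2r}64^{1-r}-\tfrac{35}4r\big)\big\}\le1,
\]
as $e^{2r}64^{1-r}\le e^2<35/4$. It follows that
\[
N_{j,i}=\int\exp\{2r(S_{j,i}-\tfrac18S_{j-1,i})\}\,d\overline\Pi_j
\]
is a supermartingale in $i$, started at 1. The event
$G_j=\{\max_iN_{j,i}<e^{rH}\}$ thus satisfies
$\PP(G_j^c)\le e^{-(j-j_*)H}$. Since $\frac1{2r}+\frac18\le1$, H\"older's
inequality and $\overline\Pi_j\le2\,\overline\Pi_{j-1}$ give
$Z_{j,i}\le N_{j,i}^{1/(2r)}(2Z_{j-1,i})^{1/8}$. Consequently, on $G_j$ and
for every $i$,
\begin{equation}\label{descend}
Z_{j,i}\ge e^H\quad\Longrightarrow\quad Z_{j-1,i}>e^{4H}/2\ge e^H .
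\end{equation}

\smallskip\noindent{\sl Step 3: the final level.} We claim that, for every
integer $r\ge1$,
\begin{equation}\label{level}
\PP(\wh\jmath_{n_0}\ge j_*+2r-1)\le3e^{-rH}.
\end{equation}
Suppose that $\wh\jmath_{n_0}\ge j_*+2r-1$ and that $G_j$ holds for all
$j\ge j_*+r$. Take $j$ with $j_*+r-1\le j\le j_*+2r-2$. The time
$i=\tau_{j+1}$ is finite, and $Z_{j',i}\ge e^H$ for some $j'\ge j+1$.
Applying (\ref{descend}) at the levels $j',j'-1,\dots,j+1$ shows that $E_j$
occurs. So $r$ consecutive events $E_j$ occur. By (\ref{chain}), the
probability in (\ref{level}) is at most
$e^{-rH}+\sum_{r'\ge r}e^{-r'H}\le3e^{-rH}$.

\smallskip\noindent{\sl Step 4: conclusion.} Let $r=\lceil t/H\rceil$ and
$j=j_*+2r-2$. Then
\[
m^2\le B_j^2\le64m^2\cdot64^{2(r-1)}\le64m^2e^{9t/H}.
\]
By (\ref{level}) and (\ref{ville}), with probability at least $1-4e^{-t}$ we
have $\tau_{j+1}=\infty$ and $Z_j^*\le e^{H+1.05+t}$. In that case
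$|p_i|\le B_j$ for all $i$, and $Z_{j,n_0}\le Z_j^*$. The contribution of
$l=j$ to $Z_{j,n_0}$ is one half of the quantity $Z_{n_0}$ defined by
(\ref{SZ}) with $B=B_j$. Hence $\log Z_{n_0}\le H+2+t$. Lemma \ref{compare}
with $B=B_j$ now gives the required bound for each fixed $\lambda$, with
probability at least $1-8e^{-t}$. Since $H\ge1$, replacing $t$ by $t+\log8$
only changes $C$. We pass to the infimum as in the proof of Theorem
\ref{main}.
\end{proof}

\noindent{\sc Remarks.}\smallskip

\noindent 1. The structure of the spaces $V_J$ enters only through
(\ref{choiceJ}). Theorems \ref{main} and \ref{adapt} therefore hold, with
the same proofs, for any countable family of finite-dimensional spaces $V_J$
and any probability weights $\pi_J$. The infimum is then over $J$ and
$g\in V_J$, with $d_J+\log(1/\pi_J)$ in place of $\kappa(\lambda)$.\smallskip

\noindent 2. For fixed design, the remainder in the sparsity oracle
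inequality is proportional to $\sigma^2$ alone. Theorem \ref{lower} below
shows that $\sigma^2+L^2$ is the right factor when $\mu$ is
unknown.\smallskip

\noindent 3. The absolute constants produced by our proofs are large, and
the priors have exponentially many components. We do not know whether the
bound of Corollary \ref{corL} can be attained in polynomial time.

\section{Lower bounds}

\noindent In this section $W$ is $N(0,\sigma^2)$ and independent of $X$, and
$\X$ contains at least $M+1$ points, each of them a measurable set. The
rates (\ref{rates}) are optimal by Tsybakov (2003). We first check, by
standard testing arguments, that the remainder in (\ref{oracle}) depends
correctly on all the parameters jointly. The minimum with $L^2$ below is
unavoidable, since the estimator 0 has loss at most $L^2$.

\begin{theorem}\label{lower}
Let $\sigma\ge0$, $L>0$, and let $1\le s\le M$ be an integer. There are
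functions $f_1,\dots,f_M$ with values in $\{0,L\}$ that have the following
property. For every $t\ge1$ and every estimator $\check f$, there exist
$\mu$ and $f=\fl$, with $M(\lambda)\le s$ and $|f|\le L$, such that
\[
\PP\Big(\|\check f-f\|^2\ge
c\min\Big\{L^2,\ m^2\,\frac{s\log(eM/s)+t}n\Big\}\Big)\ge\frac{e^{-t}}{24}.
\]
\end{theorem}
\begin{proof}
Let $b=\lfloor\log_2(1+M/s)\rfloor$ and $D=sb$, so that
$\frac14s\log(eM/s)\le D\le M$. Choose distinct points $x_0,\dots,x_D$ and
split $x_1,\dots,x_D$ into $s$ blocks of size $b$. The dictionary consists
of the $s(2^b-1)\le M$ functions $L{\bf 1}_A$, where $A$ is a non-empty
subset of a block, completed by zero functions. Every $f=L{\bf 1}_A$ with
$A\subset\{x_1,\dots,x_D\}$ is then a sum of at most $s$ of its elements.
In what follows, the mass of $\mu$ that is not specified is put at $x_0$.

Put $\beta=L^2/m^2$. The Hellinger affinity of $N(0,\sigma^2)$ and
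$N(L,\sigma^2)$ is $e^{-L^2/(8\sigma^2)}\ge1-2\beta$, read as 0 if
$\sigma=0$. Suppose that two of the functions $f$ differ at a single point
of mass $\alpha\le1/4$. The affinity of the two laws of the sample is at
least $(1-2\alpha\beta)^n\ge e^{-4n\alpha\beta}$. By Le Cam's inequality
[Tsybakov (2009), Lemma 2.3], the two error probabilities of any test add up
to at least half the squared affinity, hence to at least
\begin{equation}\label{lecam}
\tfrac12e^{-8n\alpha\beta}.
\end{equation}

First give $x_1$ the mass $\alpha=\min\{1/4,t/(8n\beta)\}$. By
(\ref{lecam}), for $f=0$ or for $f=L{\bf 1}_{\{x_1\}}$ we have
$|\check f(x_1)-f(x_1)|\ge L/2$ with probability at least $e^{-t}/4$. The
loss is then at least $\alpha L^2/4\ge c\min\{L^2,m^2t/n\}$.

Next give each of $x_1,\dots,x_D$ the mass
$\alpha=\min\{1/(4D),1/(8n\beta)\}$. Let $\Xi\le D$ be the number of these
points at which $|\check f-f|\ge L/2$. By (\ref{lecam}), the average of
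$\EE\,\Xi$ over the $2^D$ functions $f$ is at least $D/(4e)\ge D/12$. For
one of them, therefore, $\PP(\Xi\ge D/24)\ge1/24$. On this event the loss is
at least $\alpha L^2D/96\ge c\min\{L^2,m^2D/n\}$. The larger of the two
bounds gives the theorem.
\end{proof}

It is natural to ask for one estimator that combines Theorem \ref{main} and
Corollary \ref{coradapt}, that is, one that satisfies (\ref{oracle}) with
$B=m$ for all $m$ and all $t$. No such estimator exists. Devroye, Lerasle,
Lugosi and Oliveira (2016) found an obstruction of this kind for estimating
a mean under heavy tails. Here it occurs for Gaussian noise of known
variance and $M=1$, and it comes from the unknown design.

\begin{theorem}\label{impossible}
Let $\sigma=1$, $M=1$ and $f_1={\bf 1}_{\{x_1\}}$. Let $C_0\ge1$ and
$n\ge528C_0^2$. There is no estimator $\check f$ such that
\begin{equation}\label{wish}
\PP\Big(\|\check f-f\|^2>C_0(1+L^2)\,\frac tn\Big)\le e^{-t}
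\end{equation}
for all $\mu$, all $f=Lf_1$ with $L\ge0$, and all $t\ge1$.
\end{theorem}
\begin{proof}
Suppose that (\ref{wish}) holds. Put $s=8C_0$, $L^2=33C_0$ and $u=sL^2$, so
that $1\le u\le n/2$. Consider two laws of the sample, with designs
supported on $\{x_0,x_1\}$. Under $P_1$, $\mu\{x_1\}=s/n$ and $f=Lf_1$.
Under $P_0$, $\mu\{x_1\}=u/n$ and $f=0$. As $s\le u$,
\[
K(P_1,P_0)\le-n\log(1-u/n)+sL^2/2\le3u .
\]
Let $E=\{\check f(x_1)\ge L/2\}$. Under $P_1$, the loss on $E^c$ exceeds
$sL^2/(4n)\ge C_0(1+L^2)/n$. So (\ref{wish}) with $t=1$ gives
$P_1(E)\ge1/2$, and in particular $P_0(E)>0$. Applying (\ref{dv}) to
$G={\bf 1}_E\log(1/P_0(E))$, we get
\[
\tfrac12\log(1/P_0(E))\le3u+\log2<4u .
\]
Thus $P_0(E)>e^{-8u}$. But under $P_0$ the loss on $E$ is at least
$uL^2/(4n)>8C_0u/n$. This contradicts (\ref{wish}) for $f=0$ and $t=8u$.
\end{proof}

\appendix
\section{}

\noindent We recall Maurey's approximation argument, which BTW use for the
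same purpose.

\begin{lemma}\label{maurey}
Let $\max_j\|f_j\|\le B$ and $\sum_j|\lambda_j|\le1$. For every integer
$s\ge1$ there is $\lambda'$ with $M(\lambda')\le s$ and
$\|{\sf f}_{\lambda'}-f\|^2\le\|\fl-f\|^2+B^2/s$.
\end{lemma}
\begin{proof}
Let $g_1,\dots,g_s$ be independent random functions, each equal to
${\rm sign}(\lambda_j)f_j$ with probability $|\lambda_j|$ and to 0 with the
remaining probability. Their average $\bar g$ involves at most $s$ of the
$f_j$ and has mean $\fl$. Hence
\[
\EE\|\bar g-f\|^2=\|\fl-f\|^2+\frac1s\,\EE\|g_1-\fl\|^2
\le\|\fl-f\|^2+\frac{B^2}s,
\]
and some realization of $\bar g$ satisfies the same bound.
\end{proof}

\end{document}
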